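# The sharp waist inequality for Alexandrov spaces and for Hausdorff measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an $n$-dimensional Alexandrov space of curvature $\ge1$. We prove that every continuous map $X\to\mathbb R^k$, $0<k<n$, has a fiber whose $(n-k)$-dimensional Hausdorff measure is at least $|S^{n-k}|\operatorname{vol}X/|S^n|$. This answers a question of Gromov. For $X=S^n$ it also settles the Hausdorff measure form of the waist problem. The main tool extends the Voronoi cell estimate of Li and Rong from loops to minimal sets of any dimension.

## 1. Introduction

Throughout, $n=m+k$ with $m,k\ge1$, and $\operatorname{vol}=\mathcal H^n$.

### Previous results

Almgren's min-max theory [Al2] shows that a sufficiently regular map $S^n\to\mathbb R^k$ has a fiber of volume at least $|S^m|$. Together with the Heintze–Karcher tube inequality [HK], it gives the bound $|S^m|\operatorname{vol}X/|S^n|$ on smooth manifolds with $\sec\ge1$; see [G3, Me]. Two problems remained.

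1. **Singular spaces.** Gromov expected the same bound for Alexandrov spaces. He noted that it passes to noncollapsed limits of smooth manifolds, but that in general even a properly formulated tube bound was unavailable [G3]. In [G4] he asks for an extension of Almgren's method to Alexandrov spaces.

2. **Hausdorff measure.** For continuous maps on $S^n$, Gromov proved a nonsharp bound for $\mathcal H^m$ [G1]. He proved the sharp bound for Minkowski content [G2], which can exceed $\mathcal H^m$. The sharp bound for $\mathcal H^m$ is recorded as open in [AHK], where it is proved for odd maps.

For $k=1$ one can use the Lévy–Gromov isoperimetric inequality, which is known in singular spaces [CM]. The difficulty is higher codimension.

### New results

**Theorem 1.** *Let $X$ be an $n$-dimensional Alexandrov space of curvature $\ge1$, and let $f:X\to\mathbb R^k$ be continuous. Then for some $y$,*
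$$\mathcal H^m(f^{-1}(y))\ge \frac{|S^m|}{|S^n|}\operatorname{vol}X .$$

The bound is attained by the natural map $\Sigma*S^{k-1}\to\mathbb R^k$ on the spherical join, for every $m$-dimensional $\Sigma$ of curvature $\ge1$.

For a general lower curvature bound $\kappa$, let $\operatorname{sn}$ solve $\operatorname{sn}''+\kappa\operatorname{sn}=0$ with $\operatorname{sn}(0)=0$ and $\operatorname{sn}'(0)=1$. Put $\operatorname{cs}=\operatorname{sn}'$ and
$$\tau(R)=|S^{k-1}|\int_0^{R_0}\operatorname{cs}^m t\,\operatorname{sn}^{k-1}t\,dt ,$$
where $R_0=R$ if $\kappa\le0$ and $R_0=\min\{R,\pi/(2\sqrt\kappa)\}$ if $\kappa>0$.

**Theorem 2.** *Let $X$ be a compact $n$-dimensional Alexandrov space without boundary, with curvature $\ge\kappa$ and diameter $\le D$. Every continuous $f:X\to\mathbb R^k$ has a fiber with*
$$\operatorname{vol}X\le\tau(D)\,\mathcal H^m(f^{-1}(y)).$$

For $\kappa=1$ we have $\tau(\pi)=|S^n|/|S^m|$, so Theorem 1 follows. If $X$ has boundary, pass to its double, which doubles the volume and at most doubles the measure of each fiber.

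### Method

Li and Rong [LR] bound $\operatorname{vol}X$ by the length and turning angle of a loop. They divide $X$ into Voronoi cells centered on the loop. A first variation inequality confines each cell to a thin slab in a tangent cone, whose volume they then estimate. For a closed geodesic their constant is our $\tau(D)$ with $m=1$.

We use the same scheme for an $m$-dimensional set with no known regularity (Proposition 6). The new step is to perturb the distance by a random combination of squared distance functions before forming the cells. Second-order information then comes from a convex function on Euclidean space, and no second derivatives on $X$ are needed.

We produce the set by min-max on pairs consisting of a cycle and a dominating measure. Tightening, replacements and the use of disjoint balls are adapted from Pitts [Pi]. The viscosity notion of minimality follows White [Wh]. The contact set arguments are related to those of Savin [Sv], Santilli [Sa] and Brendle [Br]. The packing argument in Section 3 is Perelman's [Pe].

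## 2. Background

From now on $X$ is as in Theorem 2. We write $\omega_m$ for the volume of the unit ball in $\mathbb R^m$. "Rectifiable" means countably $m$-rectifiable, and $|\cdot|$ on matrices is the Hilbert–Schmidt norm.

### Alexandrov geometry

See [BGP, AKP, Pt] for the standard facts.

**(A1)** The tangent cone $T_bX$ is an $n$-dimensional cone of curvature $\ge0$. In any such cone, the lines through the apex form a Euclidean factor. Angles are lower semicontinuous under convergence of geodesics.

Let $\uparrow_b^x$ be the direction of a chosen geodesic from $b$ to $x$, and put $\log_bx=|bx|\uparrow_b^x$. The first variation formula reads
$$d_b(\operatorname{dist}_x^2/2)(v)=-\max\langle\log_bx,v\rangle,$$
where the maximum is over all choices of geodesic.

**(A2)** The map $\log_b$ does not decrease distances when $T_bX$ has its $\kappa$-cone metric. Hence it does not decrease volume, and the cone volume element is $\operatorname{sn}^{n-1}t\,dt\,de$. In the usual cone metric, $|\log_bx\,\log_bx'|\ge c_1|xx'|$, with $c_1=c_1(\kappa,D)>0$.

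The function $u_x=\int_0^{\operatorname{dist}_x}\operatorname{sn}$ satisfies $u_x''\le\operatorname{cs}(\operatorname{dist}_x)$ along unit-speed geodesics. The functions $\operatorname{dist}_x^2/2$ are $\Lambda$-concave for some $\Lambda=\Lambda(\kappa,D)>0$. Here *$\lambda$-concave* means $u''\le\lambda$ along unit-speed geodesics.

**(A3)** A Lipschitz map from a measurable subset of $\mathbb R^m$ to $X$ has almost everywhere a differential. It is a linear map into the Euclidean factor of the tangent cone ([Ly] and the splitting theorem). The area formula holds [Ki]. Thus a rectifiable set has, at almost every point $b$, a tangent plane given by a linear isometry $\iota_b:\mathbb R^m\to T_bX$.

**(A4)** A Lipschitz semiconcave function $\psi$ has a Lipschitz gradient flow. Two gradient curves $a,a'$ satisfy, for almost every time,
$$\tfrac{d}{dt}\tfrac12|aa'|^2\le-d_a\psi(\log_aa')-d_{a'}\psi(\log_{a'}a).$$

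**(A5)** The space $X$ admits a bi-Lipschitz embedding in some $\mathbb R^\nu$ [Zo, Theorem 2]. We fix one.

Every small $r$-ball in $X$ lies in a domain that contracts to a point by a $C$-Lipschitz homotopy of duration $r$, with $C=C(X)$ [FMY, Theorem 3.1]. Extension over the skeleta of a Whitney decomposition, as in [Al1], therefore gives a Lipschitz retraction $W\to X$ from an open neighborhood $W\subset\mathbb R^\nu$.

There is a nonzero class $[X]\in H_n(X;\mathbb Z_2)$ [GP]. By the retraction, it remains nonzero in $W$.

### Chains

All chains are compactly supported flat chains mod $2$ in $\mathbb R^\nu$. They compute the mod $2$ homology of open sets. See [Fl] and [Fe, 4.2.26].

**(C1)** A cycle of finite mass is given by a rectifiable set with multiplicity one, its *carrier*. Cycles of bounded mass in a compact set form a compact set in the flat topology.

**(C2)** For each $\varepsilon>0$, a positive-dimensional cycle of sufficiently small flat norm bounds a chain of mass $<\varepsilon$ in the $\varepsilon$-neighborhood of its support. To see this, take a small filling and cut it along a level set of the distance to the support. Then cap off the small slice using the isoperimetric inequality with its distance estimate.

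**(C3)** Let $A\subset\mathbb R^\nu$ be compact with $\mathcal H^m(A)<\infty$. Every neighborhood $U$ of $A$ contains a neighborhood that can be deformed within $U$ into a polyhedron of dimension $\le m$ and measure $\le C\mathcal H^m(A)$. This is the Federer–Fleming projection [DS, Proposition 3.1], followed by a radial projection in each $m$-cell that is not entirely covered.

Let $\mathcal Z$ be the space of finite-mass $m$-cycles supported in $X$, with the flat metric. If $T\in\mathcal Z$ has carrier $E$, put $\|T\|=\mathcal H^m|_E$ and $\mathbf M(T)=\mathcal H^m(E)$, **using the metric of $X$**.

**Lemma 3.** *If $T_i\to T$ in $\mathcal Z$ and $\|T_i\|\to\mu$ weakly, then $\|T\|\le\mu$.*

*Proof.* Fix $\eta>0$. By (A3) and [Ki], almost every $a\in E$ is a density point of a subset of $E$ admitting a $(1+\eta)$-bi-Lipschitz map $\pi$ into $\mathbb R^m$. Extend each coordinate of $\pi$ to $X$ with the same Lipschitz constant. By Hadamard's inequality, $\pi$ has Jacobian at most $(1+\eta)^m$ on every rectifiable set.

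For almost every radius of a ball $B$ centered at $a$, a subsequence of $T_i|_B$ converges to $T|_B$. For such small balls,
$$(1-O(\eta))\|T\|(B)\le\mathbf M(\pi_\#(T|_B))\le(1+\eta)^m\mu(\bar B).$$
Apply the Vitali covering theorem and let $\eta\to0$. ∎

## 3. A tube inequality

### Distance coordinates

Fix a small $\delta_0>0$. Call a list $q_1,\dots,q_N\in X$ *admissible* if it contains a maximal $\delta_0$-separated set. With $c_0=c_1\delta_0/4$, such a list has the following property.

> $(*)$ Let $K$ be a cone of curvature $\ge0$ and dimension $\le n$. Suppose $v_j\in K$ satisfy $|v_j|\le D$ and $|v_iv_j|\ge c_1|q_iq_j|$. Then $\max_j|\langle v_j,w\rangle|\ge c_0|w|$ for every $w$ in the Euclidean factor of $K$.

Otherwise, write $K=\mathbb Rw\times K'$. At least $c\delta_0^{-n}$ of the $v_j$ have $c_1\delta_0/2$-separated projections to $K'$. A ball of radius $D$ in $K'$ contains at most $C\delta_0^{1-n}$ such points. This is impossible for small $\delta_0$.

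For an admissible list, put
$$\Psi=(\operatorname{dist}_{q_j}^2/2)_{j=1}^N:X\to\mathbb R^N.$$
Let $\Xi_0(b)$ consist of the linear maps $\xi:\mathbb R^m\to\mathbb R^N$ of the form
$$(\xi w)_j=-\langle\log_bq_j,\iota w\rangle,$$
where $\iota$ is a linear isometry into the Euclidean factor of $T_bX$. Call $\xi$ *unambiguous* if, for its $\iota$, it does not depend on the chosen geodesics. This holds whenever $d_b\Psi\circ\iota$ is linear. In particular, it holds for almost every tangent plane of a rectifiable set.

Let $\Xi(b)$ consist of all limits of maps $\xi_i\in\Xi_0(b_i)$ with $b_i\to b$. These sets are nonempty and compact, and $\Xi$ has closed graph.

**Lemma 4.**

(a) *Every $\xi\in\Xi(b)$ satisfies $c_0|w|\le|\xi w|\le C|w|$.*

(b) *$X$ is a countable union of compact sets on which $\Psi$ is bi-Lipschitz.*

(c) *If $\xi_b\in\Xi_0(b)$ is unambiguous and $\xi\in\Xi(b)$ has the same range, then $\xi=\xi_bS$ with $S$ orthogonal.*

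*Proof.* Part (a) follows from $(*)$.

(b) Let $\gamma$ be a unit-speed geodesic from $a$. At interior points its direction lies in the Euclidean factor, so $|(\Psi\circ\gamma)'|\ge c_0$ almost everywhere. By semiconcavity, these derivatives converge at time zero to the right derivative. Hence $|d_a\Psi(v)|\ge c_0|v|$ for all $v\in T_aX$.

It follows that the closed sets
$$\{a:\ |\Psi(a')-\Psi(a)|\ge c_0|aa'|/2\text{ whenever }|aa'|<1/l\},\qquad l\in\mathbb N,$$
cover $X$. Cover each by finitely many compact subsets of diameter $<1/l$.

(c) Write $\xi=\lim\xi_i$, where $\xi_i$ is defined by $\iota_i$ and $v_j^i=\log_{b_i}q_j$. We may assume the chosen geodesics converge, defining $v_j=\log_bq_j$. Suppose $\xi w'=\xi_bw$ with $|w|=1$, and let $\iota$ define $\xi_b$.

Choose points $x^\pm$ joined to $b$ by unique geodesics whose directions are $\delta$-close to $\pm\iota w$. Put $e_i^\pm=\uparrow_{b_i}^{x^\pm}$. By (A1),
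$$\liminf\angle(e_i^+,e_i^-)\ge\pi-2\delta,\qquad \limsup\langle v_j^i,e_i^\pm\rangle\le\pm\langle v_j,\iota w\rangle+D\delta .$$
Let $\delta\to0$ along a diagonal sequence, and pass to a limit of the cones $T_{b_i}X$. The vectors $e_i^\pm$ converge to opposite unit vectors $\pm e$. The two inequalities force $\langle v_j^\infty,e\rangle=\langle v_j,\iota w\rangle$.

Thus $\iota_\infty w'-e$ lies in the Euclidean factor and is orthogonal to every $v_j^\infty$. By $(*)$ it vanishes, so $|w'|=1$. ∎

### Minimal sets

A *test* at $b$ is a pair $(u,F)$ such that:

- $u$ is Lipschitz and $\lambda$-concave near $b$;
- $F$ is smooth near $\Psi(b)\in\mathbb R^N$, with all partial derivatives positive.

Evaluating derivatives at $\Psi(b)$, set
$$\mathcal L_\xi(u,F)=m\Big(\lambda+\Lambda\sum_j\partial_jF\Big)+\operatorname{tr}(\xi^TD^2F\,\xi).$$

**Definition.** A closed set $A\subset X$ is *minimal* in an open set $U$ if the following holds for every admissible list. Whenever $(u,F)$ is a test at $b\in A\cap U$ and $(u+F\circ\Psi)|_A$ has a local minimum at $b$, some $\xi\in\Xi(b)$ satisfies $\mathcal L_\xi(u,F)\ge0$.

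We write $H^+$ for the pseudoinverse of a positive semidefinite matrix $H$.

**Lemma 5.** *Let $A$ be minimal in $U$, let $B\subset A$ be compact, and let $\ell:\mathbb R^N\to\mathbb R^l$ be linear. For continuous $u$ and smooth $F$, define the convex function*
$$\varphi(\beta)=\max_B\,(\beta\cdot\ell\Psi-u-F\circ\Psi).$$
*Suppose $\varphi$ is twice differentiable at $\beta$, with Hessian $H$. Let $b$ be a maximizer lying in $U$ and in the interior of $B$ relative to $A$. Suppose $(u,F-\beta\cdot\ell)$ is a test at $b$.*

*Then $\nabla\varphi(\beta)=\ell\Psi(b)$. Moreover, for some $\xi\in\Xi(b)$, the range of $\ell\xi$ lies in the range of $H$ and*
$$\operatorname{tr}\big((\ell\xi)^TH^+\ell\xi\big)\le\mathcal L_\xi(u,F-\beta\cdot\ell).$$

*Proof.* The vector $\ell\Psi(b)$ is a subgradient of $\varphi$, which gives the first claim.

Fix $\eta>0$. For $b'\in A$ near $b$, put $\Delta=\ell\Psi(b')-\ell\Psi(b)$ and $e=(H+\eta I)^{-1}\Delta$. Then
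$$(u+F\circ\Psi-\beta\cdot\ell\Psi)(b')\ge e\cdot\ell\Psi(b')-\varphi(\beta+e)\ge-\varphi(\beta)+\tfrac12\Delta^T(H+\eta I)^{-1}\Delta .$$
Subtracting the last quadratic term from $F-\beta\cdot\ell$ therefore gives a test with a local minimum at $b$. Minimality yields the asserted inequality with $(H+\eta I)^{-1}$ in place of $H^+$. Let $\eta\to0$ and use compactness of $\Xi(b)$. ∎

**Proposition 6 (tube inequality).** *Let $A$ be minimal in $U$, with $\mathcal H^m(A\cap U)<\infty$. Let $A'$ be the rectifiable part of $A\cap U$. Let $\Omega$ be the set of points at distance $<R$ from $A$ all of whose nearest points in $A$ lie in $U$. Then*
$$\operatorname{vol}\Omega\le\tau(R)\,\mathcal H^m(A').$$

*Proof.* By Lemma 4(b), almost all of $A'$ is a countable disjoint union of compact sets $E_l$ with two properties:

- $\Psi$ maps $E_l$ bi-Lipschitzly into an $m$-dimensional $C^1$ submanifold.
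- Each $b\in E_l$ has a tangent plane $\iota_b$, and $\xi_b=d_b\Psi\circ\iota_b$ is unambiguous, with range tangent to that submanifold.

The Jacobian of $\Psi|_{E_l}$ is $J_b=\det(\xi_b^T\xi_b)^{1/2}$. The remainder $A''=(A\cap U)\setminus\bigcup E_l$ is purely unrectifiable. By Lemma 4(b), so is $\Psi(A'')$.

*Step 1: perturbed nearest points.* Let $B_\varepsilon\subset\mathbb R^N$ be the ball of radius $\varepsilon$ about $(2\varepsilon,\dots,2\varepsilon)$. Fix $x\in\Omega$. For $\beta\in B_\varepsilon$, minimize $u_x+\beta\cdot\Psi$ on $A$, and call the minimum $-\varphi(\beta)$. For small $\varepsilon$, every minimizer $b$ lies in $U$ and satisfies $|xb|<R$.

By Alexandrov's theorem, Lemma 5 applies for almost every $\beta$, with $B=A$, $F=0$ and $\ell=-I$. It gives $\nabla\varphi=-\Psi(b)$ and some $\xi\in\Xi(b)$ with
$$\operatorname{ran}\xi\subset\operatorname{ran}H,\qquad \operatorname{tr}(\xi^TH^+\xi)\le m(\operatorname{cs}|xb|+C\varepsilon).\tag{1}$$
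In particular, $\operatorname{rank}H\ge m$.

Almost all of $B_\varepsilon$ is covered by countably many sets on which $\nabla\varphi$ is Lipschitz and $H$ is injective on a fixed coordinate $m$-plane. Apply the area formula on translates of that plane, and then Fubini's theorem. It follows that the preimage under $\nabla\varphi$ of a purely unrectifiable set is null. Thus, for almost every $\beta$, all minimizers lie in $\bigcup E_l$.

*Step 2: the slab condition.* Let $C_l$ be the set of $\beta\in B_\varepsilon$ having a minimizer $b\in E_l$. Almost everywhere on $C_l$, the map $-\nabla\varphi$ takes values in $\Psi(E_l)$. Hence $\operatorname{ran}H\subset\operatorname{ran}\xi_b$ almost everywhere on $C_l$.

By (1), the ranges of $H$, $\xi$ and $\xi_b$ coincide. Let $\det'H$ be the product of the nonzero eigenvalues of $H$. Lemma 4(c) and the arithmetic–geometric mean inequality give
$$J_b^2/\det{}'H=\det(\xi^TH^+\xi)\le(\operatorname{cs}|xb|+C\varepsilon)_+^m.\tag{2}$$

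Let $h_b(x)\in\mathbb R^m$ be the component of $\operatorname{sn}|xb|\uparrow_b^x$ along $\iota_b$, with all choices made measurably. First variation at a minimizer gives $(\xi_b^T\beta-h_b(x))\cdot w\ge0$ for every $w\in\mathbb R^m$. Therefore
$$h_b(x)=\xi_b^T\beta.\tag{3}$$

Define
$$\rho_b(h)=\frac{\mathcal H^{N-m}\{\beta\in B_\varepsilon:\xi_b^T\beta=h\}}{J_b\,|B_\varepsilon|}.$$
This is a probability density on $\mathbb R^m$, supported in $|h|\le C\varepsilon$.

Apply the coarea formula [Fe, 3.2.22] to $\nabla\varphi$ on $C_l$, where its coarea factor is $\det'H$. Using (2) and (3), and summing over $l$, we obtain
$$1\le\int_{A'\cap B(x,R)}(\operatorname{cs}|xb|+C\varepsilon)_+^m\,\rho_b(h_b(x))\,d\mathcal H^m(b).\tag{4}$$

*Step 3: the volume of a slab.* Fix $b$ and integrate the integrand of (4) over $x\in B(b,R)$, using (A2).

Write $T_bX=\mathbb R^m\times K'$ and substitute $(h,v)=(\operatorname{sn}t)\,e$. The cone volume element becomes $dh\,dv/|\operatorname{cs}t|$. A nonnegative radial function has no larger integral on $K'$ than on $\mathbb R^k$. The integral over $x$ is thus at most
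$$\sup_{|h|\le C\varepsilon}\int_{\mathbb R^k}\ \sum_{t<R:\ \operatorname{sn}^2t=|h|^2+|v|^2}\frac{(\operatorname{cs}t+C\varepsilon)_+^m}{|\operatorname{cs}t|}\,dv .$$
Here $t\ge0$, and $t\le\pi/\sqrt\kappa$ if $\kappa>0$.

This bound is independent of $b$. The integrals of $1/|\operatorname{cs}t|$ occurring in it are uniformly bounded, even near a zero of $\operatorname{cs}$. So deleting $C\varepsilon$ from the numerator changes it by $O(\varepsilon)$. As $\varepsilon\to0$, it therefore tends to $\tau(R)$.

For each $x\in\Omega$, (4) holds for all small $\varepsilon$. Fatou's lemma and Fubini's theorem finish the proof. ∎

## 4. Stationary measures

A *variation* supported in a compact set $\Gamma$ is a pair $(\Phi,g)$ with these properties:

- $\Phi:[0,1]\times X\to X$ is Lipschitz, $\Phi_0=\mathrm{id}$, $\Phi_t(\Gamma)\subset\Gamma$, and $\Phi_t$ is the identity outside $\Gamma$.
- $g$ is continuous and vanishes outside $\Gamma$.
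- For every rectifiable $E$,
$$\mathcal H^m(\Phi_tE)\le\int_EJ_t\,d\mathcal H^m,\qquad J_t=\exp\int_0^tg\circ\Phi_s\,ds.\tag{5}$$

A finite measure $\mu$ is *stationary* in an open set $U$ if $\int g\,d\mu\ge0$ for every variation supported in a compact subset of $U$.

**Lemma 7.** *If $\mu$ is stationary in $U$, then $A=\operatorname{supp}\mu$ is minimal in $U$.*

*Proof.* Suppose a test $\psi=u+F\circ\Psi$ violates minimality at $b$, and normalize $\psi(b)=0$. Adding $\operatorname{dist}_b^4$ to $u$ makes the minimum strict and changes $\lambda$ arbitrarily little. Since $\Xi$ has closed graph, there is a ball $\bar B(b,3r)\subset U$ on which the test is defined, $\mathcal L_\xi\le-c<0$ for all $\xi\in\Xi(\cdot)$, and $\psi>0$ on $A\setminus\{b\}$.

Add a large multiple of $(\operatorname{dist}_b-r)_+^3$ to $u$, so that $\psi>1$ where $2r\le\operatorname{dist}_b\le3r$. The concavity bound $\lambda$ becomes a continuous function, unchanged on $\bar B(b,r)$. Choose a continuous $\chi\ge\max_\xi\mathcal L_\xi$ that is negative on $\bar B(b,r)$.

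Take $0<\eta<1$ so small that $A\cap\{\psi<\eta\}\subset B(b,r)$. Let $G$ be smooth and concave, with $G'>0$ below $\eta$ and $G=0$ above $\eta$. Let $\Phi$ be the gradient flow of the semiconcave function $G\circ\psi$, extended by zero. Put $g=G'(\psi)\chi$. Then $\int g\,d\mu<0$, so proving (5) gives a contradiction.

For nearby points $a,a'$, put $\Delta=\Psi(a')-\Psi(a)$ and
$$Q=\Big(\lambda+\Lambda\sum\partial_jF\Big)|aa'|^2+D^2F(\Delta,\Delta).$$
The concavity bounds for $u$ and $\Psi_j$, together with $\partial_jF>0$, give
$$d_a\psi(\log_aa')\ge\psi(a')-\psi(a)-\tfrac12Q-o(|aa'|^2).$$
Insert this and the symmetric inequality into (A4). The term $(G'(\psi(a'))-G'(\psi(a)))(\psi(a')-\psi(a))$ is nonpositive. Hence, uniformly along the flow,
$$\tfrac d{dt}\tfrac12|aa'|^2\le G'(\psi(a))\,Q+o(|aa'|^2).\tag{6}$$

Let $\sigma$ be a bi-Lipschitz parametrization of a piece of $E$, and fix $t$. For almost every parameter value, $\Phi_s\sigma$ and $\Psi\Phi_s\sigma$ are differentiable at $s=0$, at $s=t$, and for almost every $s$. Let $\gamma_s$ be the Gram matrix of the first differential, and let $P_s$ be the second differential.

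Integrate (6) and let the two parameter values approach each other. As matrix-valued measures in $s$, we get
$$d\gamma_s\le2G'(\psi)\Big[\Big(\lambda+\Lambda\sum\partial_jF\Big)\gamma_s+P_s^TD^2F\,P_s\Big]ds .$$
The right side is at most $C\gamma_s\,ds$. So $\gamma_s$ has bounded variation with nonpositive singular part. If $\gamma_t$ is nondegenerate, then $\gamma_s$ is uniformly nondegenerate for $s\le t$. In that case $P_s\gamma_s^{-1/2}\in\Xi_0(\Phi_s\sigma)$, and taking traces gives
$$d\log\det\gamma_s\le2g(\Phi_s\sigma)\,ds.$$
The area formula now gives (5). ∎

## 5. Min-max

### Sweepouts

A map from the torus $\mathbb T^k$ to a metric space has *oscillation* $<\varepsilon$ if each point has a neighborhood whose image has diameter $<\varepsilon$. The map need not be continuous.

Let $y\mapsto T_y\in\mathcal Z$ have sufficiently small oscillation. Restrict it to the vertices of a fine grid. Using (C2) inductively, assign to each positive-dimensional cell $\sigma$ a small chain $T(\sigma)$ in $W$, of dimension $m+\dim\sigma$, with $\partial T(\sigma)=T(\partial\sigma)$.

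The sum over the $k$-cells defines Almgren's class in $H_n(W;\mathbb Z_2)$; see [Al1] and [Pi, 4.6]. The same filling procedure constructs chain homotopies. Thus the class is independent of the choices and invariant under homotopies of sufficiently small oscillation. In particular, uniformly small changes of the family preserve it.

Call the family a *sweepout* if this class is nonzero. Define
$$L=\inf\{l:\text{ there are sweepouts of arbitrarily small oscillation with all masses }\le l\}.$$
A family with very small masses is uniformly close to zero, so $L>0$. In Sections 5 and 6 we assume $L<\infty$.

**Lemma 8.** *Let $T^i$ be sweepouts with uniformly bounded masses and oscillations tending to zero. Suppose every subsequential limit of cycles $T^i_{y_i}$ has mass $\le l$. Then there are sweepouts of arbitrarily small oscillation with all masses $\le l$.*

*Proof.* The set $\{\mathbf M\le l\}$ is compact by (C1) and Lemma 3. The distance from $T_y^i$ to this set tends to zero uniformly in $y$. Replace each $T_y^i$ by a nearest point in it. ∎

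Call a compact set $\mathcal T\subset\{\mathbf M\le L\}$ *minimizing* if it contains the images of sweepouts of arbitrarily small oscillation. By Lemmas 3 and 8, $\{\mathbf M\le L\}$ is minimizing. Sections 5 and 6 prove the following.

**Theorem 9.** *Every minimizing set contains a cycle $T$ with*
$$\operatorname{vol}X\le\tau(D)\,\frac{L+\mathbf M(T)}2 .$$
*In particular, $\operatorname{vol}X\le\tau(D)L$.*

### A critical pair

Let
$$\mathcal P=\{p=(T,\mu):\ T\in\mathcal Z,\ \|T\|\le\mu,\ |p|:=\mu(X)\le L\}.$$
With the flat and weak topologies this is a compact metrizable space. Fix a product metric.

A variation acts continuously on pairs by
$$(T,\mu)\mapsto(\Phi_{t\#}T,\ \Phi_{t*}(J_t\mu)).$$
By (5), it preserves the inequality $\|T\|\le\mu$. It changes $|p|$ by $t\int g\,d\mu+o(t)$, uniformly in $p$.

For closed $\Gamma\subset X$, a *$\delta$-path from $p$ in $\Gamma$* is a finite sequence in $\mathcal P$ starting at $p$ such that:

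- consecutive terms are less than $\delta$ apart;
- each term $q$ agrees with $p$ outside $\Gamma$, in both components, and satisfies $|q|\le|p|$.

Call $p$ *reducible in $\Gamma$* if there are $\eta>0$ and a neighborhood $\mathcal V$ of $p$ with the following property. For every $p'\in\mathcal V$ and every $\delta>0$, some $\delta$-path from $p'$ in $\Gamma$ ends at mass $\le|p'|-\eta$.

A point $a\in X$ is *exceptional* for $p$ if $p$ is reducible in every closed ball of positive radius about $a$.

**Proposition 10.** *Let $\mathcal T$ be minimizing. There is $p=(T,\mu)\in\mathcal P$ with $T\in\mathcal T$ and $|p|=L$, such that $\mu$ is stationary in $X$ and $p$ has fewer than $3^k$ exceptional points.*

*Proof.* Put $\mathcal K=\{(T,\mu)\in\mathcal P:T\in\mathcal T\}$. Let $\mathcal S\subset\mathcal K$ be the compact set of stationary pairs of mass $L$.

Suppose the proposition fails. Each $p\in\mathcal S$ is then reducible in each of $3^k$ closed balls of a common radius $r(p)$, with centers more than $4r(p)$ apart. Cover $\mathcal S$ by finitely many open sets $\mathcal V_l\subset\mathcal P$ that witness this, with a common gain $\eta>0$. Put $\mathcal V=\bigcup\mathcal V_l$.

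*Step 1: lift to pairs.* Take sweepouts $T^i$ in $\mathcal T$ with oscillations tending to zero. On a sufficiently fine triangulation, interpolate the vertex measures $\|T^i_\alpha\|$ linearly to obtain $\mu^i_y$.

By Lemma 3, every subsequential limit of $(T^i_{y_i},\mu^i_{y_i})$ lies in $\mathcal K$. Replace these pairs by nearest points of $\mathcal K$. We obtain maps $p^i:\mathbb T^k\to\mathcal K$ with oscillations tending to zero, whose first components are sweepouts.

*Step 2: tighten.* Choose an open set $\mathcal V'\supset\mathcal S$ with closure in $\mathcal V$. By compactness there are finitely many variations $(\Phi^j,g_j)$ and continuous functions $\chi_j:\mathcal K\to[0,1]$ such that
$$\int g_j\,d\mu\le-c<0\ \text{ on }\operatorname{supp}\chi_j,\qquad \sum_j\chi_j>0\ \text{ on }\{|p|=L\}\setminus\mathcal V'.$$
Let $\Theta(p)$ result from applying these variations successively for times $t\chi_j(p)$. For small fixed $t$,
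$$|\Theta(p)|\le|p|-\tfrac{ct}2\sum_j\chi_j(p),\qquad\Theta(\mathcal K\cap\mathcal V')\subset\mathcal V .$$
The compact set $\Theta(\mathcal K)\setminus\mathcal V$ therefore contains no pair of mass $L$.

The map $\Theta$ is continuous and homotopic to the inclusion. Replacing $p^i$ by $\Theta\circ p^i$, we may assume that for some $\eta'>0$,
$$|p_y^i|>L-\eta'\quad\Longrightarrow\quad p_y^i\in\mathcal V.$$

*Step 3: reduce in disjoint balls.* Take cubical grids so fine that the diameter of $p^i$ on each vertex star tends to zero uniformly. For each vertex $\alpha$, choose a continuous $t_\alpha:\mathbb T^k\to[0,1]$ supported in its open star. Arrange that at every point some $t_\alpha$ equals $1$. Each support meets at most $3^k-1$ others.

Call $\alpha$ *high* if $|p^i_\alpha|>L-\eta'$. Its pair lies in some $\mathcal V_l$, which supplies $3^k$ balls. We choose one of them, $\Gamma_\alpha$, so that high vertices with intersecting supports receive disjoint balls. To do so, process the vertices in increasing order of radius. A previously chosen ball meets at most one of the current $3^k$ options, so a choice always remains.

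For high $\alpha$, take a $1/i$-path from $p_\alpha^i$ in $\Gamma_\alpha$ that lowers the mass by $\eta$. Parametrize it as a step function $(T_\alpha(t),\mu_\alpha(t))$ on $[0,1]$. Set
$$\tilde T^i_y=T^i_y+\sum_{\alpha\text{ high}}\big(T_\alpha(t_\alpha(y))-T_\alpha(0)\big).$$
These families have uniformly bounded masses and oscillations tending to zero. Replacing $t_\alpha$ by $st_\alpha$ gives a homotopy to $T^i$, so they are sweepouts.

Let $\tilde T$ be a subsequential limit of $\tilde T^i_{y_i}$. Passing to a further subsequence, we may assume:

- $p^i_{y_i}\to(T,\mu)$;
- the balls active at $y_i$ are fixed disjoint balls $\Gamma_j$;
- the corresponding path terms converge to $(T_j,\mu_j)$.

The starting points of these paths also converge to $(T,\mu)$. Thus $(T_j,\mu_j)$ agrees with $(T,\mu)$ outside $\Gamma_j$ and has no larger mass. Since $\tilde T$ equals $T_j$ on $\Gamma_j$ and equals $T$ elsewhere,
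$$\mathbf M(\tilde T)\le\mu(X)+\sum_j\big(\mu_j(X)-\mu(X)\big).$$

Consider a vertex with $t_\alpha(y_i)=1$. If it is high along a subsequence, one summand is at most $-\eta$. Otherwise $\mu(X)\le L-\eta'$. In both cases $\mathbf M(\tilde T)\le L-\min\{\eta,\eta'\}$. By Lemma 8, this contradicts the definition of $L$. ∎

## 6. Density of the critical measure

Fix $p=(T,\mu)$ from Proposition 10. Put $A=\operatorname{supp}\mu$, and let $E$ be the carrier of $T$. By Lemma 7, $A$ is minimal in $X$. It remains to compare $\mathcal H^m|_A$ with $\mu$. The usual monotonicity formula requires an upper curvature bound, so we use Section 3 in its place.

**Lemma 11 (replacements).** *Suppose $p$ is not reducible in $\bar B(a,\rho)$. Let $V\subset Y\subset B(a,\rho)$, with $V$ open and $Y$ compact. There are pairs $p_i=(T_i,\mu_i)\to p$ and $p_i^*=(T_i^*,\mu_i^*)$, with $\mu_i^*\to\mu^*$, such that:*

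(a) *$p_i^*=p_i$ outside $Y$, and $\mu_i^*(Y)\le\mu_i(Y)$.*

(b) *$\operatorname{supp}\mu^*$ is minimal in $B(a,\rho)$ and agrees with $A$ outside $Y$.*

(c) *With $A_i=\operatorname{supp}\mu_i^*$, we have $\mu_i^*=\|T_i^*\|=\mathcal H^m|_{A_i}$ on $V$.*

(d) *If $b\in A_i$, $r\le D$ and $B(b,r)\subset V$, then $\mu_i^*(B(b,r))\ge cr^m$, with $c=c(X)>0$. Consequently, $A_i\to\operatorname{supp}\mu^*$ locally in $V$ in the Hausdorff sense.*

*Proof.* There are $p_i\to p$ and $\delta_i>0$ such that no $\delta_i$-path from $p_i$ in $\bar B(a,\rho)$ lowers the mass by $1/i$. The endpoints of $\delta_i$-paths from $p_i$ in $Y$ form a compact set. Let $p_i^*$ minimize mass in this set, and pass to a convergent subsequence. This gives (a).

Suppose $\mu^*$ were not stationary in $B(a,\rho)$. A fixed variation would then lower $|p_i^*|$ by at least $ct$, for all $t$ in a fixed interval and all large $i$. Sampling this deformation would extend the path and contradict the choice of $p_i$. Lemma 7 gives (b).

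The minimizing property of $p_i^*$ similarly shows that $\mu_i^*$ is stationary in $V$. It also gives $\mu_i^*=\|T_i^*\|$ on $Y$, since any excess can be removed continuously.

Moreover, $T_i^*$ minimizes mass in sufficiently small balls in $V$. Indeed, a competitor $T'$ of smaller mass in such a ball gives a pair $(T',\mu_i^*+\|T'\|-\|T_i^*\|)$ within $\delta_i$ of $p_i^*$.

For $b\in A_i\cap V$, let $v(s)>0$ be the mass of $T_i^*$ in the Euclidean ball of radius $s$ about $b$. Suppose $m\ge2$. Fill the slice at radius $s$ using the Euclidean isoperimetric inequality, and retract the filling to $X$. This gives $v\le C(v')^{m/(m-1)}$ for almost every small $s$. If $m=1$, the slice is nonzero by minimality, so $v'\ge c$.

In either case $\|T_i^*\|$ has positive lower density at $b$. A measure of the form $\mathcal H^m|_{E'}$ with finite mass has density zero at $\mathcal H^m$-almost every point outside $E'$ [Fe, 2.10.19]. This proves (c).

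For (d), apply Proposition 6 to $A_i$ with $U=B(b,r)$ and $R=r/2$. Then $\Omega\supset B(b,r/2)$. Bishop–Gromov comparison gives $cr^n\le Cr^k\mu_i^*(B(b,r))$. ∎

**Proposition 12.** *We have $\mathcal H^m(A)<\infty$. If $A'$ is the rectifiable part of $A$, then $\mu\ge2\mathcal H^m$ on $A'\setminus E$.*

*Proof.*

*Step 1: a uniform lower bound.* Let $a$ be nonexceptional, and choose $\rho$ as in Lemma 11. For $a'\in A\cap B(a,\rho/2)$ and small $r$, make a replacement with $Y=\{r\le\operatorname{dist}_{a'}\le3r\}$ and $V$ the corresponding open annulus.

We claim that $\operatorname{supp}\mu^*$ meets the sphere of radius $2r$ about $a'$. Otherwise its part in $B(a',2r)$ is compact and nonempty. Minimize $F\circ\Psi$ on that part, where
$$F(y)=\sum y_j-K|y-\Psi(a')|^2,\qquad Kc_0^2>N\Lambda .$$
For small $r$, the partial derivatives of $F$ lie in $(0,2)$. Hence $\mathcal L_\xi(0,F)\le2mN\Lambda-2Kmc_0^2<0$, contradicting Lemma 11(b).

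Parts (a) and (d) of that lemma now give
$$\mu(\bar B(a',3r))\ge cr^m,\tag{7}$$
uniformly for $a'\in A$ near $a$ and small $r$. The constant depends only on $X$, and there are finitely many exceptional points. Thus $\mathcal H^m(A)<\infty$.

*Step 2: typical points.* By (A3) and the density theorems [Ki], [Fe, 2.10.19], almost every $a\in A'\setminus E$ is nonexceptional and has the following properties:

- A compact rectifiable piece of $A'$ through $a$ blows up to a plane $P=\iota_a(\mathbb R^m)$, and $\xi_a=d_a\Psi\circ\iota_a$ is unambiguous.
- Both $\|T\|$ and the part of $\mu$ outside this piece have $m$-density zero at $a$.
- $\mu(B(a,r))/(\omega_mr^m)\to\theta$, where $\theta$ is the Radon–Nikodym density of $\mu$ with respect to $\mathcal H^m|_{A'}$.

By (7), the whole set $A$ blows up to $P$. We must prove $\theta\ge2$.

Put $\Psi_r=(\Psi-\Psi(a))/r$ and $u_r=(u-u(a))/r$. In the rescaled space $r^{-1}X$, the concavity bounds of these functions are multiplied by $r$. The sets $\Xi$ are unchanged, and minimality can be tested with $\Psi_r$. As $r\to0$, the functions converge to $d_a\Psi$ and $d_au$. Write $y^\perp$ for the component of $y\in\mathbb R^N$ orthogonal to $\operatorname{ran}\xi_a$.

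Let $\mathcal U$ consist of the nonnegative linear combinations of functions $\operatorname{dist}_x^2$, where $x$ is joined to $a$ by a unique geodesic. The directions of these geodesics are dense. Choose $2m$ of them close to an orthonormal basis of $P$ and its negative. They show that every linear function on $P$ of norm $\le1$ is the restriction of some $d_au$, with $u\in\mathcal U$ and $\operatorname{Lip}d_au\le C$. In particular, we can choose $u^1\in\mathcal U$ with
$$d_a\Big(u^1+\sum\Psi_j\Big)=0\quad\text{on }P.\tag{8}$$

*Step 3: replacements also blow up to $P$.* Make replacements with $Y=\bar B(a,r)$ and $V=B(a,r)$. Let $A^*\subset T_aX$ be any subsequential limit, as $r\to0$, of the rescaled supports of the measures $\mu^*$. Outside the closed unit ball, $A^*=P$.

Minimality passes to the limit in the following form. Let $u\in\mathcal U$, and let $O\subset T_aX$ be an open ball meeting $A^*$. Suppose $F$ has positive partial derivatives on $d_a\Psi(\bar O)$. Suppose also that $d_au+F\circ d_a\Psi$ attains its minimum on $A^*\cap\bar O$ only inside $O$. Then, at some minimum point,
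$$\operatorname{tr}(\xi^TD^2F\,\xi)\ge0\quad\text{for some }\xi\in\Xi(a).\tag{9}$$
This follows by minimizing $u_r+F\circ\Psi_r$ on the approximating sets and using the closed graph of $\Xi$.

Suppose $v\in A^*\setminus P$, and write $T_aX=P\times K'$. Take $\operatorname{dist}_x^2/(2|ax|)$, with $\uparrow_a^x$ close to the direction of the $K'$-component of $v$. Add a small element of $\mathcal U$ to cancel its differential on $P$. This gives $u^0\in\mathcal U$ with $d_au^0=0$ on $P$ and $d_au^0(v)<0$.

Take $u=Ku^0+u^1$ with $K$ large, then $F(y)=\sum y_j-\eta|y|^2$ with $\eta$ small. The minimum on $A^*\cap\bar B(0,2)$ is attained only in the interior. This contradicts (9), so $A^*\subset P$.

Identify $P$ with $\mathbb R^m$. If $A^*\ne P$, some closed ball in $P$, with center $w_0$, meets $A^*$ only at one boundary point $w_1$. Write $y=\xi_aw+y^\perp$, and take $u=u^1$ and
$$F(y)=\sum y_j-\eta\big(e^{-\alpha|w-w_0|^2}+K|y^\perp|^2\big).$$
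The resulting function has a strict minimum on $A^*$ at $w_1$.

If $\xi^\perp=0$, Lemma 4(c) shows that the trace in (9) has the sign of $2\alpha m-4\alpha^2|w_1-w_0|^2$. This is negative for large $\alpha$. By compactness of $\Xi(a)$, a large $K$ makes the trace negative for every $\xi\in\Xi(a)$. Finally, a small $\eta$ makes the partial derivatives positive. This contradicts (9). Hence $A^*=P$.

*Step 4: the replacements almost cover a disc.* Fix a small $s>0$. Add to the admissible list points $x_1,\dots,x_m$, joined to $a$ by unique geodesics whose directions are close to an orthonormal basis of $P$. List them first, and define $\ell(y)_j=y_j/|ax_j|$ for $j\le m$.

We may arrange that the singular values of $\ell\xi_a$ lie in $[1-s,1+s]$. The new $\xi_a$ is still unambiguous. Redefine $y^\perp$ and $u^1$ for this list. Each coordinate of $z=\ell(\Psi-\Psi(a))$ is $(1+O(r))$-Lipschitz on $B(a,2r)$. So $z$ has Jacobian at most $1+O(r)$ on rectifiable subsets of this ball.

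By Lemma 4(c) and compactness, we can fix $K$ with the following property. If $\xi\in\Xi(a)$ and $2K|\xi^\perp|^2\le|\ell\xi|^2$, then the singular values of $\ell\xi$ lie in $(1-2s,1+2s)$.

Take $r$ small and then $i$ large. Apply Lemma 5 in $r^{-1}X$ to $B=A_i\cap\bar B(a,(1-s)r)$, with $|\beta|<1-3s$ and
$$u=\eta^{-1}u^1_r,\qquad F(y)=\eta^{-1}\sum y_j+\tfrac12|\ell y|^2-K|y^\perp|^2 .$$
Here $\eta>0$ is fixed small enough that $F-\beta\cdot\ell$ has positive partial derivatives on the relevant bounded set.

By (8), the function being minimized converges on $P$ to $\frac12|\ell\xi_aw-\beta|^2-\frac12|\beta|^2$. Step 3 and Lemma 11(d) show that its minimizers are interior, uniformly in $\beta$. For almost every $\beta$, Lemma 5 therefore gives
$$\operatorname{tr}\big((\ell\xi)^TH^+\ell\xi\big)+2K|\xi^\perp|^2\le|\ell\xi|^2+O(r).$$

For small $r$, the choice of $K$ and the closed graph property put the singular values of $\ell\xi$ in $(1-2s,1+2s)$. Thus $H$ is invertible and $\operatorname{tr}H^{-1}\le m+O(s)$. Hence $\det H\ge1-O(s)$.

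The gradient of a convex function is injective on the set where its Hessian is positive definite. Since $\nabla\varphi=z(b)/r$, the area formula gives
$$|z(A_i\cap B(a,r))|\ge(1-O(s))\,\omega_mr^m.\tag{10}$$

*Step 5: parity.* Choose $r'\in(r,(1+s)r)$ such that, along a subsequence, $T_i|_{B(a,r')}\to T|_{B(a,r')}$.

The chain $z_\#(T_i^*-T_i)$ is a compactly supported $m$-cycle in $\mathbb R^m$, so it is zero. For top-dimensional chains, flat norm equals mass. Consequently,
$$\mathbf M\big(z_\#(T_i^*|_{B(a,r')})\big)\longrightarrow\mathbf M\big(z_\#(T|_{B(a,r')})\big)=o(r^m).$$
The left side is the measure of the set of points with an odd number of preimages in the carrier of $T_i^*|_{B(a,r')}$.

By Lemma 11(c), all but $o(r^m)$ of the set in (10) thus has at least two preimages. The area formula and Lemma 11(a) give
$$(1+O(r))\,\mu(\bar B(a,(1+s)r))\ge2(1-O(s))\,\omega_mr^m-o(r^m).$$
Let $r\to0$ and then $s\to0$. We obtain $\theta\ge2$. ∎

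*Proof of Theorem 9.* We have $\mu\ge\mathcal H^m$ on $E$ and $\mu\ge2\mathcal H^m$ on $A'\setminus E$. Therefore
$$2\mathcal H^m(A')\le2\mathbf M(T)+2\mathcal H^m(A'\setminus E)\le\mathbf M(T)+L .$$
Apply Proposition 6 to the nonempty set $A$, with $U=X$, and let $R\downarrow D$. ∎

## 7. From continuous maps to sweepouts

**Proposition 13.** *Let $f:X\to\mathbb R^k$ be continuous, and suppose its fibers $A_y$ satisfy $\sup_y\mathcal H^m(A_y)<\infty$. There is a continuous family $T_y\in\mathcal Z$ with $\operatorname{supp}T_y\subset A_y$, and hence $\mathbf M(T_y)\le\mathcal H^m(A_y)$. On a large cube with opposite faces identified, this family is a sweepout.*

*Proof.* Extend $f$ continuously to $\mathbb R^\nu$. The sets
$$U_\varepsilon(y)=\{x\in\mathbb R^\nu:\operatorname{dist}(x,X)<\varepsilon,\ |f(x)-y|<\varepsilon\}$$
form a neighborhood basis of $A_y$.

*Fiber classes.* Choose polyhedral cycles $Z_i$ representing $[X]$ in the $1/i$-neighborhood of $X$. Choose piecewise linear maps $f_i$ within $1/i$ of $f$ near $X$.

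For $1/i<\varepsilon/4$ and generic $y'$ with $|y'-y|\le\varepsilon/2$, the slice $Z_i\cap f_i^{-1}(y')$ defines a class $c_\varepsilon(y)\in H_m(U_\varepsilon(y))$. It is independent of the choices. To compare two choices, slice a homology between the cycles, a homotopy between the maps, and the preimage of a path between the values. In particular, inclusion sends $c_\delta(y')$ to $c_\varepsilon(y)$ whenever $\delta+|y-y'|\le\varepsilon/2$.

*Existence.* By (C3), $c_\varepsilon(y)$ has a representative of mass $\le C\mathcal H^m(A_y)$. Let $\varepsilon\to0$ and take a flat subsequential limit $T_y$. It is supported in $A_y$. By (C2), it represents $c_\varepsilon(y)$ for every $\varepsilon$.

By (C1), $T_y$ has multiplicity one. Thus $\mathbf M(T_y)\le\mathcal H^m(A_y)$, with no loss of constant.

*Uniqueness.* Suppose a finite-mass $m$-cycle $Z$ is supported in $A_y$ and bounds in every neighborhood of $A_y$. For a linear map $\pi:\mathbb R^\nu\to\mathbb R^{m+1}$, the compact set $\pi(A_y)$ is Lebesgue null. So $\pi_\#Z$ bounds top-dimensional chains of arbitrarily small mass, and $\pi_\#Z=0$.

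For almost every $\pi$, almost every point of the carrier has positive Jacobian and is the only preimage of its image. This follows from Fubini's theorem, because a generic affine subspace of codimension $m+1$ through a given point meets an $\mathcal H^{m+1}$-null set nowhere else. Therefore $Z=0$.

*Continuity.* Let $y_i\to y$. Every subsequential limit of $T_{y_i}$ is supported in $A_y$. By (C2) and compatibility of the classes, it represents every $c_\varepsilon(y)$. Uniqueness identifies it with $T_y$. Compactness now gives $T_{y_i}\to T_y$.

*Nontriviality.* Take a cube whose interior contains $f(X)$. The family vanishes near its boundary. By (C3) and compactness of the cube, for each $\varepsilon$ there is $\delta$ such that
$$H_j(U_\delta(y))\to H_j(U_\varepsilon(y))\quad\text{is zero for all }j>m\text{ and all }y\text{ in the cube}.\tag{11}$$

On a fine grid, compare the small fillings $T(\sigma)$ with the chains $Z(\sigma)=Z_i\cap f_i^{-1}(\sigma)$, taken in general position. Both assignments are chain maps. By (C2), both chains lie in $U_\delta(y_\sigma)$, where $y_\sigma$ is the center of $\sigma$. Here $\delta$ is as small as we wish if the grid is fine and $i$ is large.

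At a vertex, $T(\sigma)-Z(\sigma)$ bounds a chain $Q(\sigma)$ in this neighborhood. Inductively, for a positive-dimensional cell,
$$T(\sigma)-Z(\sigma)-Q(\partial\sigma)$$
is a cycle of dimension greater than $m$. By (11), it bounds a chain $Q(\sigma)$ in a slightly larger neighborhood.

There are only $k$ such steps. So all chains can be kept in $W$, and they vanish near the boundary of the cube. Summing over the $k$-cells shows that Almgren's class is $[Z_i]=[X]\ne0$. ∎

*Proof of Theorem 2.* Put $w=\operatorname{vol}X/\tau(D)$, and suppose every fiber has measure less than $w$. Proposition 13 gives a continuous sweepout with $\mathbf M(T_y)<w$ for all $y$. Hence $L\le w$.

Theorem 9 gives $L\ge w$. So $L=w$, and the compact set $\{T_y\}$ is minimizing. Applying Theorem 9 to this set gives a value $y$ with
$$w\le\frac{w+\mathbf M(T_y)}2<w,$$
a contradiction. ∎
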